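# Embedded disks that are stationary for an anisotropic area; the one-sided curvature estimate and the limit foliation

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper describes the embedded disks in $\mathbf R^3$ that are stationary for an anisotropic surface energy, with no assumption on their area. For the area functional, such a description is the main result of the four papers [CM1]–[CM4] of Colding and Minicozzi. The argument here uses none of their estimates, so it also gives a short proof in their case.

Let $F$ be an even function on $\mathbf R^3$, positively homogeneous of degree one, and smooth and positive away from $0$. For a unit vector $\nu$, let $\Psi(\nu)$ be the restriction of $D^2F(\nu)$ to $\nu^\perp$. A surface with unit normal $\nu$ and second fundamental form $A$ is *$F$-minimal* if it is stationary for $\int F(\nu)$, that is, if $\operatorname{tr}(\Psi(\nu)A)=0$. We assume throughout that, after a linear change of coordinates and multiplication of $F$ by a constant,
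$$1\le \Psi(\nu)\le 5\quad\text{for all }\nu. \tag{P}$$
For instance, the cubic anisotropy $F(\nu)=|\nu|+\kappa|\nu|^{-3}\sum\nu_i^4$ satisfies (P) for $0\le\kappa\le 1/5$.

**Theorem 0.1.** *Let $\Sigma_j$ be compact embedded $F$-minimal disks with $\partial\Sigma_j\subset\partial B_{R_j}$, where $R_j\to\infty$, and suppose that $\sup_{B_1\cap\Sigma_j}|A|\to\infty$. After passing to a subsequence and rotating coordinates, there is a Lipschitz curve $\mathcal S:\mathbf R\to\mathbf R^3$ with $x_3(\mathcal S(t))=t$ such that:*

1. *On compact subsets of $\mathbf R^3\setminus\mathcal S$, the $\Sigma_j$ have bounded curvature and converge to the foliation by horizontal planes.*
2. *The curvature of $\Sigma_j$ blows up at every point of $\mathcal S$.*
3. *For each $t$, there are spiraling multi-valued graphs in $\Sigma_j$ that converge to $\{x_3=t\}\setminus\{\mathcal S(t)\}$.*

Rescaled helicoids are examples whenever $F$ is invariant under rotation about the $x_3$-axis. Indeed, $\Psi$ is then diagonal in the frame of asymptotic directions of the helicoid.

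**Theorem 0.2.** *There exists $\epsilon>0$ with the following property. Let $\Sigma\subset B_{2r_0}\cap\{x_3>0\}$ be a compact embedded $F$-minimal disk with $\partial\Sigma\subset\partial B_{2r_0}$. Then every component of $B_{r_0}\cap\Sigma$ that meets $B_{\epsilon r_0}$ is a graph on which $|A|^2\le r_0^{-2}$.*

The plane in this one-sided estimate can be replaced by a second surface:

**Corollary 0.3.** *There exists $\epsilon>0$ with the following property. Let $\Sigma_1,\Sigma_2$ be disjoint compact embedded $F$-minimal surfaces with boundaries in $\partial B_1$. If $\Sigma_1$ is a disk and $\Sigma_2$ meets $B_\epsilon$, then $|A|\le1/\epsilon$ on $\Sigma_1\cap B_\epsilon$.*

Earlier curvature estimates for $F$-minimal surfaces assume a restriction on the normals [J], stability [L], [CM5], or an area bound [W1]. None of these is available for the surfaces of Theorem 0.1. For the recent existence theory, see [DD], [DHW]. To my knowledge, the theorems above are new for every $F$ that is not a linear transform of area. They do not follow from the isotropic case by perturbation, since the sequences degenerate. The original proofs also use harmonicity of the coordinate functions and monotonicity of area ratios, which are not available here.

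There are two limitations. I do not know whether (P) is needed. It is used only for the Bernstein theorem in Lemma A.1, and the results hold for every uniformly elliptic even $F$ for which that lemma holds. Also, [CM4] shows that exactly two multi-valued graphs spiral together, and I do not prove this count.

Here is an outline. Part I shows that the *lowest* sheet of a disk near a plane is a graph, by an improvement of flatness in the style of [Sa]. Part II contains the main new step: two neighboring sheets of a disk can be joined in only one place. Sheets that are very close therefore form a multi-valued graph around a small "core". In Part III we follow such a graph downward, one turn at a time, and show that its cores descend at a definite rate. This gives Theorem 0.2. The comparison made there, between a sum of separations and the growth of the height, is adapted from Part III of [CM4]. Part IV proves Theorem 0.1. Facts about stable surfaces and area bounds are collected in two appendices.

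**Notation.** Extrinsic balls, intrinsic balls and planar disks are written $B_r$, $\mathcal B_r$ and $D_r$, and $\pi$ is vertical projection. Constants depend only on $F$, and are uniform when $F$ is composed with linear maps from a compact set.

An $F$-minimal surface has Gauss curvature $K\le0$, and $|A|^2\le C|K|$. Graphs solve a quasilinear equation in divergence form. The difference of two solutions with bounded gradient solves a linear uniformly elliptic equation, so the strong maximum principle, the Harnack inequality and interior estimates apply to it. The first variation along a vector field $X$ is
$$\int F(\nu)\operatorname{div}X-\langle \nu,D_{DF(\nu)}X\rangle . \tag{0.4}$$

A *disk system* in a convex open set $U$ is a properly embedded $F$-minimal surface $\Sigma\subset U$ with simply connected components. A closed curve $c\subset\Sigma$ has a *winding number* $m:\Sigma\setminus c\to\mathbf Z$, which has compact support and jumps by one across $c$. By the maximum principle, the support of $m$ lies in the convex hull of $c$. Hence the intersection of a disk system with a convex open set is again a disk system. So is any union of its components.

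For $x\in\Sigma$, let $\varrho(x)$ be the largest $r\le\operatorname{dist}(x,\partial U)$ such that $|A|\le1/r$ on $\mathcal B_r(x)$. This function is positive and intrinsically $1$-Lipschitz. In the metric $\hat g=\varrho^{-2}g$, balls of a given radius have uniformly bounded area.

A *barrier* for $\Sigma$ is a properly embedded $F$-minimal surface each of whose components is disjoint from $\Sigma$ or contained in it.

# Part I. The lowest sheet

## I.1. Surfaces above a plane

The two lemmas of this section make no topological assumption.

**Lemma I.1.1.** *Let $\Sigma\subset\{x_3>0\}$ be a properly embedded $F$-minimal surface in $D_1\times(-1,1)$, with a point of height at most $t\le1/400$ over $D_{1/2}$. On $D_{9/10}$ set*
$$u(x)=\min\Big\{\tfrac1{20},\ \inf_{y\in\Sigma}\big(y_3+|x-\pi(y)|\big)\Big\}.$$
*Then $u$ is a supersolution of the graph equation, and $\|u\|_{W^{1,3/2}(D_{7/8})}\le Ct$. Moreover, $\Sigma$ has a point of height at most $t^{1/2}$ over each $x\in D_{7/8}$ outside a set of measure $Ct^{3/4}$.*

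*Proof.* Where $u<1/20$, the infimum is attained at some $y$. If a smooth function touches $u$ from below at such an $x$, then a translate of its graph touches $\Sigma$ from below at $y$. So $u$ is a viscosity supersolution, hence a weak one.

Since $|\nabla u|\le1$, it is a nonnegative supersolution of a linear uniformly elliptic equation. The weak Harnack inequality and the usual gradient bound for supersolutions give the $W^{1,3/2}$ estimate. If $y$ is not over $x$, then $u$ has slope $-1$ at $x$ in the direction of $\pi(y)$. The last claim now follows from Chebyshev's inequality. ∎

**Lemma I.1.2.** *There exist $c,\epsilon>0$ with the following property. Let $\Sigma\subset\{x_3>0\}$ be a properly embedded $F$-minimal surface in $B_1$ that meets $B_\epsilon$. Split its components into two families $\Sigma'$ and $\Sigma''$. Then, over three quarters of $D_c$ in measure, the lowest point of $\Sigma$ has height at most $c$ and belongs to one and the same family.*

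*Proof.* Let $\Gamma$ be the surface that Lemma A.2 gives for $\Sigma'$ and $\Sigma''\cup\{x_3=0\}$. It has bounded curvature and does not cross the plane. So there are $c,\epsilon_*>0$ such that each component of $\Gamma\cap(D_{2c}\times(0,c))$ with a point of height $t\le\epsilon_*$ is a graph over $D_{2c}$ of height at most $Ct$.

These graphs cut the cylinder into open layers. We count the graphs themselves as layers too. Let $V$ be the lowest layer that contains a point of $\Sigma$ over $D_c$. It contains such a point of height at most $C\epsilon$. If $V$ is a graph, then it lies in $\Sigma'$ or in $\Sigma''$, and we are done.

Otherwise $V\cap\{x_3<\epsilon_*\}$ is connected and misses $\Gamma$, so it meets only one of the two families. Apply Lemma I.1.1, rescaled, to $\Sigma\cap V$. For small $\epsilon$, this surface has a point of height less than $\epsilon_*$ over three quarters of $D_c$. By the choice of $V$, the lowest point of $\Sigma$ over each such position lies in $V\cap\{x_3<\epsilon_*\}$. ∎

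## I.2. Improvement of flatness

**Proposition I.2.1.** *There exists $\epsilon>0$ with the following property. Let $\Sigma\subset\{x_3>0\}$ be a disk system in $D_1\times(-1,1)$ with a point of height $t\le\epsilon$ over $D_{1/2}$. Then the lowest points of $\Sigma$ over $D_{1/2}$ form the graph of a smooth function with $C^2$ norm at most $Ct$.*

*Proof.* We first prove a compactness statement. Consider disk systems $\Sigma_j$ as above, with points of height at most $t_j\to0$. We allow the integrands to be bounded vertical shears of $F$, and we may assume that they converge. Let $L$ be the constant coefficient linearization of the limit equation at $0$. Let $\bar u_j(x)$ be the height of the lowest point of $\Sigma_j$ over $x$.

*Claim. A subsequence of $\bar u_j/t_j$ converges uniformly on $D_{2/3}$ to a solution of $Lh=0$.*

Let $u_j\le\bar u_j$ be given by Lemma I.1.1, and put $v_j=u_j/t_j$. By Fubini's theorem and Fatou's lemma, there is $a\in(3/4,4/5)$ such that a subsequence of $v_j$ is bounded in $W^{1,3/2}(\partial D_a)$. So we may assume that $v_j\to b$ uniformly on $\partial D_a$.

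Let $h$ be the continuous function on $\overline{D_{7/8}}$ that equals $b$ on $\partial D_a$, vanishes on $\partial D_{7/8}$, and solves $Lh=0$ elsewhere. If $\varphi$ is a smooth strict subsolution of $L$, then $t_j\varphi$ is a strict subsolution of the graph equation for large $j$. Comparison therefore gives
$$v_j\ge h-o(1)\quad\text{on }D_{7/8}.$$

It follows that there are $\eta_j\to0$ with the following property. For $x\in\partial D_a$, put $q(x)=(x,t_j(b(x)-\eta_j))$. Then $\Sigma_j\cap B_{t_j}(q(x))$ lies above the horizontal plane through $q(x)$, and it meets $B_{3\eta_jt_j}(q(x))$. The second assertion comes from the point attaining the infimum in $u_j(x)$. Set $r_j=\eta_j^{1/2}t_j$. For large $j$, Lemma I.1.2 applies in every ball $B_{r_j}(q(x))$.

Let $Q$ be the union of the balls $B_{2r_j}(q(x))$. We show that $\Sigma_j\cap Q$ contains a closed curve with nonzero winding about the $x_3$-axis. If not, the polar angle has a continuous real branch $\tilde\theta$ on $\Sigma_j\cap Q$. By compactness, $\tilde\theta$ is bounded on the part of $\Sigma_j$ in the balls of radius $r_j$.

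For $s\in\mathbf R$, let $x(s)\in\partial D_a$ have angle $s$. Split $\Sigma_j\cap B_{r_j}(q(x(s)))$ according to whether $\tilde\theta>s-\pi$ or not. On each component, $\tilde\theta$ is close to a single element of $s+2\pi\mathbf Z$, so this is a splitting into families of components.

Let $f(s)$ be the fraction of $D_{cr_j}(x(s))$ over which the lowest point of $\Sigma_j$ lies in $Q$ and has $\tilde\theta>s-\pi$. The function $f$ is continuous. By Lemma I.1.2 it takes no value in $(1/4,3/4)$. But $f\ge3/4$ for $s\ll0$, and $f\le1/4$ for $s\gg0$. This contradiction gives the closed curve.

Let $m$ be the winding number of this curve in $\Sigma_j$. By degree theory, the projection of $\operatorname{supp}m$ covers $D_{a-2r_j}$. The curve lies within $o(t_j)$ of the graph of $t_jb$ over $\partial D_a$. Comparison on $\operatorname{supp}m$ with strict supersolutions gives $x_3\le t_j(h+o(1))$ over $D_{2/3}$. Together with the lower bound, this proves the Claim.

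By the Claim and the Harnack inequality for $h$, the lowest height $\bar u$ is at most $Ct$ on $D_{3/5}$ when $\epsilon$ is small. The Claim and interior estimates for $h$ also give $r_*,t_*>0$ with the following property. Suppose that $\Sigma$ lies above an affine function $\ell$ on $D_1$, with $|\nabla\ell|\le1$, and that $\bar u(0)\le\ell(0)+t$, with $t\le t_*$. Then there is an affine function $\ell'$ with
$$|\nabla\ell'-\nabla\ell|\le Ct,\qquad |\bar u-\ell'|\le r_*t/4\ \text{ on }D_{r_*}.$$

After lowering $\ell'$ by $r_*t/4$ and rescaling, we are in the same situation with $t/2$ in place of $t$. Iterating at each point shows that $\bar u$ is $C^{1,\alpha}$ with gradient at most $Ct$. Its graph is thus an open subset of $\Sigma$, and interior estimates finish the proof. ∎

**Corollary I.2.2.** *There exists $c>0$ with the following property. Let $\Gamma$ be a barrier for a disk system $\Sigma$, and let $x\in\Gamma$ have $\varrho_\Gamma(x)\ge r$. Suppose that $y\in\Sigma$, that $|y-x|\le c^2r$, and that the open segment from $x$ to $y$ misses $\Sigma$. Then $\varrho(y)\ge cr$. The sheets through $x$ and $y$ are graphs over the disk of radius $cr$ in $T_x\Gamma$, and no point of $\Sigma$ lies between them.*

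*Proof.* At a scale that is a small multiple of $r$, the sheet of $\Gamma$ through $x$ is a graph very close to its tangent plane. If $y$ is not on this sheet, apply Proposition I.2.1 to the part of $\Sigma$ on the side of the sheet that contains $y$. Since the segment misses $\Sigma$, the point $y$ lies on the lowest sheet. ∎

# Part II. Multi-valued graphs

## II.1. Neighboring sheets

From now on, a point $x$ of a disk system comes with a choice of side, which is continued along paths. Let $x^+$ be the first point of $\Sigma$ on the normal ray to that side, and let $w(x)=|x^+-x|$. Set $w(x)=\infty$ if there is no such point.

**Lemma II.1.1.** *There exist $c_1,C_1$ such that the following hold whenever $w(x)\le c_1\varrho(x)$.*

1. *On $\mathcal B_{c_1\varrho(x)}(x)$, the function $w$ is smooth and $\varrho|\nabla w|+\varrho^2|\nabla^2w|\le C_1w$. Also, $\varrho(x^+)$ and $\varrho(x)$ are comparable.*
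2. *If $B_{C_1\varrho(x)}(x)\subset U$, then $x$ and $x^+$ are connected in $\Sigma\cap B_{C_1\varrho(x)}(x)$.*

*Proof.* The first part follows from Corollary I.2.2, with $\Gamma=\Sigma$, and the Harnack inequality.

If the second part fails, apply Lemma A.2 in that ball to the component of $x$ and the union of the other components. This gives a barrier that meets the segment $[x,x^+]$ at a point where $\varrho_\Gamma\ge cC_1\varrho(x)$. Corollary I.2.2 then gives $\varrho(x)\ge c'C_1\varrho(x)$, which is false for large $C_1$. ∎

## II.2. Close sheets are joined in only one place

For a multi-valued function $u(\rho,\theta)$ in polar coordinates, the *separation* is $W(\rho,\theta)=u(\rho,\theta+2\pi)-u(\rho,\theta)$.

**Proposition II.2.1.** *For each $T\ge1000$ there exists $\delta>0$ with the following property. Suppose that $r=\varrho(x)$, that $w(x)\le\delta r$, and that $B_{r/\delta}(x)\subset U$. Then there is a point $p$ in the tangent plane at $x$, with $|p-x|=r$, such that $\Sigma$ contains the graph of a multi-valued function $u$ over*
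$$\{|\log(\rho/r)|\le T,\ |\theta|\le T\}$$
*in polar coordinates about $p$, with $x$ at $(r,0)$. On this graph $w\le c_1\varrho$, the separation $W$ does not vanish, and*
$$\frac{|u|}\rho+|\nabla u|+\rho|\nabla^2u|+\Big|\frac\varrho\rho-1\Big|+\rho|\nabla\log w|+\rho\big|\nabla\log|W|\big|\le\frac1T. \tag{II.2.2}$$

We call this graph the *chart* at $x$, and $p$ its *center*.

*Proof.* Take a sequence $(\Sigma_j,x_j)$ with $\delta_j\to0$, normalized so that $x_j=0$ and $r=1$. We show that a subsequence satisfies the conclusion.

*Step 1: the limit surface.* By Lemma II.1.1, $w/\varrho\to0$ uniformly on each $\hat g$-ball of fixed radius about $x_j$. A subsequence of these balls converges to a connected immersed $F$-minimal surface $G$. It carries a positive $1$-Lipschitz limit function $\varrho$, and it is complete in the metric $\varrho^{-2}g$. In particular, $\varrho\to0$ along every divergent path of finite length in $G$.

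The functions $w/w(x_j)$ converge to a positive Jacobi field, so $G$ is stable.

*Step 2: all divergent paths of finite length have the same limit in $\mathbf R^3$.* Suppose not. Then there is a smooth curve $\gamma\subset G$ of finite length whose ends diverge in $G$ and converge to distinct points $p,q\in\mathbf R^3$.

Approximate longer and longer compact pieces of $\gamma$ by curves $\gamma_j\subset\Sigma_j$. Let $\gamma_j^+$ be the image of $\gamma_j$ under $x\mapsto x^+$. By Lemma II.1.1(2), the ends of $\gamma_j$ and $\gamma_j^+$ can be joined in $\Sigma_j$ within balls that shrink to $p$ and $q$. We obtain a closed curve $c_j$, which runs forward along $\gamma_j$ and backward along $\gamma_j^+$. Let $m_j$ be its winding number.

The supports of the $m_j$ lie in a fixed ball, and the length of $c_j$ is bounded away from $p$ and $q$. By Lemma B.2, $\int|m_j|$ is locally bounded in $\mathbf R^3\setminus\{p,q\}$.

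Take a small ball away from $p$ and $q$, and consider the components of $\Sigma_j$ in it that meet $\operatorname{supp}m_j$. Those that miss $c_j$ have bounded total area, and hence bounded curvature by Lemma B.1. Those that meet $c_j$ are boundedly many graphs, since $\varrho$ is bounded below on compact pieces of $\gamma$. So a subsequence of the signed measures $m_j\,d\mathrm{Area}$ converges, away from $p$ and $q$, to $\Theta\,d\mathrm{Area}$. Here $\Theta$ is an integer-valued function on a surface that is locally a finite disjoint union of smooth graphs. It has bounded support and is locally constant off $\gamma$.

The component of $\Sigma_j$ containing $c_j$ separates the ambient convex set. So its unit normals at $x$ and $x^+$ are nearly opposite. Since $c_j$ also traverses $\gamma_j$ and $\gamma_j^+$ in opposite directions, the jumps of $m_j$ across these two curves go in the same direction. Thus $\Theta$ jumps by $\pm2$ across $\gamma$.

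Intersect with a generic plane that separates $p$ from $q$. Along the resulting curves, $\Theta$ has compact support, so its jumps add up to zero. But $\gamma$ crosses the plane an odd number of times, so the jumps add up to $2$ modulo $4$. This is a contradiction.

*Step 3: conclusion.* By Step 2 and Lemma A.1, $G$ lies in a plane. It is not the whole plane, since then $\varrho(x_j)$ would tend to infinity. So $G$ is a covering of the plane punctured at a point $p$, and $\varrho=|\cdot-p|$ on $G$. This gives the multi-valued graphs and the bounds on the first four terms in (II.2.2).

Suppose that $W$ vanishes somewhere. By embeddedness it vanishes identically, so the circle $\rho=1$ lifts to a closed curve $c\subset\Sigma_j$. Its winding number is zero on the outer part of the graph, which leaves the convex hull of $c$. So it is nonzero on the inner part.

Take a point $y$ of the graph with $\rho=1/(10C_1)$. By Lemma II.1.1(2), the winding number is nonzero at $y^+$ too. Now move $y$ radially out to $\rho=2$. The point $y^+$ never meets $c$, yet it leaves the convex hull of $c$. This is impossible, so $W\ne0$.

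Finally, normalize $w$ and $|W|$ to equal one at $x_j$. They converge to positive solutions of a constant coefficient elliptic equation on the universal cover of the punctured plane. After a linear change of coordinates, these are positive harmonic functions on a surface conformal to $\mathbf C$. They are therefore constant, which bounds the last two terms. ∎

In a chart, $|W|\ge w/2$, because one of the two adjacent turns lies on the chosen side.

## II.3. Cores and their sheets

Fix $T$ large, depending only on $F$, and let $\delta$ be as in Proposition II.2.1. Call $x$ *tight* if $w(x)\le\delta\varrho(x)$. Call it a *core* if equality holds, and then call $\varrho(x)$ its *scale*.

**Lemma II.3.1.** *Let $x$ be tight, let $r=\varrho(x)$, and suppose that $B_{10r/\delta}(x)\subset U$. Then there is a core $z$ with $|z-x|\le2r$ and $\varrho(z)\le r\,(2w(x)/\delta r)^{2/3}$.*

*Proof.* Move radially to half the radius in the chart at $x$. Repeat in the chart at the new point, and stop on reaching a core. At each step $\varrho$ is nearly halved, while $w$ changes by a factor of at most $2^{1/T}$. The process stops because $\varrho$ is bounded below on compact sets. At the end, $\delta\varrho(z)=w(z)\le2w(x)(r/\varrho(z))^{1/2}$. ∎

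Moving outward instead gives a large multi-valued graph.

**Proposition II.3.2.** *Let $z$ be a core of scale $s\le R/10$, with $B_{10R/\delta}(z)\subset U$. There is a unit vector $n(z)$ with the following property. Suppose that $e_3$ makes an angle $\alpha\le1/T$ with $n(z)$. Then the chart at $z$ extends in $\Sigma$ to the graph of a function $u$ over*
$$\{s/4\le\rho\le R,\ |\theta|\le10\pi\},$$
*in horizontal polar coordinates about the center of the chart. On this graph $w\le c_1\varrho$, the gradient is at most $C/T$, and*
$$|\nabla u|\le2\alpha+(s/\rho)^{1/2}+(\rho/R)^{1/2}, \tag{II.3.3}$$
$$0.9\,\rho\le\varrho\le1.1\,\rho,\qquad c\,s\,(s/\rho)^{1/10}\le|W|\le s\,(\rho/s)^{1/10}. \tag{II.3.4}$$

We call this graph the *sheet* of $z$. The constant $c$ depends on $\delta$.

*Proof.* We work over the plane of the chart at $z$, with center $p$. We use a slightly larger sector than the one stated, so that the plane can be tilted at the end.

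Let $R'\le R$ be maximal such that the graph extends to $\rho\le R'$ with the following properties:

- $|\nabla u|\le1/100$;
- the points on the ray $\theta=0$ with $\rho\ge2s$ are tight and satisfy $\rho/2\le\varrho\le2\rho$.

Each of these points has its own chart. The center of the chart at radius $\rho$ is within $\rho/100$ of $p$. For $\rho\le1000s$ this follows by comparison with the chart at $z$. For larger $\rho$ it holds because $\varrho$ is close to the distance from the center, while $\varrho\le\rho/500$ at radius $\rho/1000$ on the ray.

So (II.2.2) gives $0.9\rho\le\varrho\le1.1\rho$, and
$$\rho|\nabla^2u|+\rho|\nabla\log w|+\rho\big|\nabla\log|W|\big|\le C/T.$$
Integration gives (II.3.4), the strict inequality $w<\delta\varrho$ on the ray for $\rho\ge 2s$, and $|W|\le CT^{-1}(s\rho)^{1/2}$.

Put $M(\rho)=\max_{|\theta|\le\pi}\rho|\nabla^2u|$. For each integer $k$, if $T$ is large depending on $k$, then
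$$M(\rho)\le C\,2^{-k}\max_{2^{-k}\le\rho'/\rho\le2^k}M(\rho')+C_k\,|W(\rho,0)|/\rho \tag{II.3.5}$$
whenever $2^{k+1}s\le\rho\le2^{-k-1}R'$.

To see this, argue by contradiction. Scale so that $\rho=1$, subtract an affine function, and divide by the maximum on the right. The normalized separations tend to zero. So the limit is a *single-valued* solution $h$ of a constant coefficient equation on an annulus. After a linear change, $h$ is harmonic in a complex coordinate $\zeta$, and $\zeta\,\partial_\zeta^2h$ is bounded and holomorphic. Its Laurent series has no constant term, because $\partial_\zeta h$ is single-valued. Cauchy's estimates bound it by $C2^{-k}$ in the middle of the annulus, which proves (II.3.5).

Fix $k$ so that $C2^{-k/2}\le1/2$, and put $\omega(\rho)=(s/\rho)^{1/2}+(\rho/R')^{1/2}$. Consider a maximum point of $M/\omega$. If it is near an end of the range, use $M\le C/T$. Otherwise use (II.3.5). In both cases, $M\le C\omega/T$ everywhere.

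On the other turns, $\rho|\nabla^2u|$ exceeds $M$ by at most $C|W|/\rho$. Integrating, we get
$$|\nabla u-\nabla u(\sqrt{sR'},0)|\le C\omega/T .$$
In particular $|\nabla u|\le C/T$. All conditions defining $R'$ now hold strictly. If $R'<R$, the chart at radius $R'$ would extend the graph, so $R'=R$. Let $n(z)$ be the normal at $(\sqrt{sR},0)$. ∎

# Part III. The descent of the cores and the proof of Theorem 0.2

## III.1. Following a spiral down

We will use the following situation in both remaining parts.

$(*)$ *The $\Sigma_j$ are disk systems in $B_{R_j}$, with $R_j\to\infty$. They have cores $z^j\to0$ whose scales tend to $0$, and $n(z^j)\to e_3$.*

Sheets are taken with $R=\delta R_j/100$, and $o(1)$ refers to $j\to\infty$. By (II.3.3) and (II.3.4), the sheets of $z^j$ converge to $\{x_3=0\}\setminus\{0\}$.

Any sequence of cores with bounded positions and bounded scales also has $n\to\pm e_3$. Otherwise, by (II.3.3), their sheets would cross those of $z^j$ at a large fixed radius.

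Given such a core, measure $\theta$ from the direction $e_1$, and choose a core $z_0$ in its chart on the ray $\theta=0$. Define a *chain* of cores as follows. Given $z_k$, with scale $s_k$ and horizontal center $p_k$, go one turn around its chart in the direction in which the height decreases. By (II.2.2), a small radial adjustment leads to a core $z_{k+1}$, and
$$|\log(s_{k+1}/s_k)|\le\tfrac1{10},\qquad|p_{k+1}-p_k|\le\tfrac1{10}s_k,\qquad|z_{k+1}-z_k|\le s_k.$$
The chain can be followed upward in the same way.

Let $u_k$ be the branch of the sheet of $z_k$ that passes through $z_k$, over the convex set
$$H_k=\{x:\langle x-p_k,e_1\rangle>s_k/2,\ |x-p_k|<R\}.$$
Let $W_k>0$ be the vertical distance from this branch to the turn below it. That turn and the graph of $u_{k+1}$ both pass through $z_{k+1}$. Hence
$$u_{k+1}=u_k-W_k\quad\text{on }H_k\cap H_{k+1}. \tag{III.1.1}$$
For $a\in H_k$ at a bounded distance $\rho$ from $p_k$, Proposition II.3.2 gives
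$$W_k(a)\ge c\,s_k(s_k/\rho)^{1/10},\qquad |u_k(a)-x_3(z_k)|\le C(s_k\rho)^{1/2}+o(1)\,\rho. \tag{III.1.2}$$

Set $t_k=s_0+\dots+s_{k-1}$.

**Proposition III.1.3.** *There exists $\sigma>0$ with the following property. Assume $(*)$, fix $\ell_0\in(0,1]$, and follow the chain down from $z^j$ to the first index $N$ with $t_N\ge\ell_0$. If $\max_{k\le N}s_k\to0$, then $x_3(z_N)\le-\sigma\ell_0+o(1)$.*

The index $N$ exists because $\varrho$ is bounded below on compact subsets of each $\Sigma_j$.

*Proof.* Let $\Lambda$ be a large constant, and put
$$\lambda(t)=\min_{k\le N}\big(s_k+|t-t_k|/\Lambda\big).$$
This function is $(1/\Lambda)$-Lipschitz. Call $k$ *good* if $\lambda(t_k)=s_k$. The minimum defining $\lambda(t)$ is always attained at a good index. So the numbers $t_k$ with $k$ good are $o(1)$-dense in $[0,t_N]$.

Let $i$ be good. Let $n$ be the first good index with $\ell:=t_n-t_i\ge\Lambda s_i$. Then $\ell=o(1)$, $s_i\le\ell/\Lambda$, and $s_n\le2\ell/\Lambda$.

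We claim that $\lambda\ge\ell/(8\Lambda)$ on a subinterval of $[t_i,t_n]$ of length $\ell/4$. If $\ell\le2\Lambda s_i$, take the first quarter. Otherwise there is no good index in the open second half, and we take the middle of that half. It follows that the $s_k$ with $i\le k<n$ and $s_k\ge\ell/(16\Lambda)$ have sum at least $\ell/4$.

The point $a=p_i+3\ell e_1$ lies in every $H_k$ with $i\le k\le n$, at distance comparable to $\ell$ from $p_k$. Summing (III.1.1) and using (III.1.2), we get
$$x_3(z_i)-x_3(z_n)\ge\ell\,\big(c\,\Lambda^{-1/10}-C\Lambda^{-1/2}-o(1)\big).$$
Fix $\Lambda$ so that the right side is at least $\sigma\ell$, for some $\sigma>0$ and all large $j$. Start at the first good index and repeat. The pieces left over at the two ends have length $o(1)$, so they change the height by $o(1)$. ∎

## III.2. The one-sided estimate

*Proof of Theorem 0.2.* We first show that there are $\epsilon,c>0$ such that
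$$\varrho\ge c\ \text{ on }\Sigma\cap B_\epsilon,\quad\text{for every disk system }\Sigma\subset\{x_3>0\}\text{ in }B_1. \tag{III.2.1}$$

Suppose not. After dilating a sequence of counterexamples slowly, we have disk systems $\Sigma_j\subset\{x_3>0\}$ in $B_{R_j}$, with $R_j\to\infty$, and points $y_j\to0$ with $\varrho(y_j)\to0$.

Let $x_j$ be the lowest point of $\Sigma_j$ with $\varrho\le1$ on the vertical segment below $y_j$, including $y_j$. By Proposition I.2.1, it is not the lowest point of $\Sigma_j$ on the segment. Points of the segment with $\varrho\ge1$ have nearly horizontal tangent planes, so they are isolated. Hence there is a highest point of $\Sigma_j$ below $x_j$. Corollary I.2.2, applied at that point, gives $c\le\varrho(x_j)\le1$, and $w(x_j)\to0$ on the lower side.

Lemma II.3.1 now gives cores $z^j$ in a bounded set, with scales tending to $0$. Proposition II.2.1 applies at $x_j$ with $T\to\infty$. The charts converge to a plane through $0$ in the closed upper half-space, which must be $\{x_3=0\}$. Any fixed number of the inward steps of Lemma II.3.1 stay in these charts, and the step lengths decrease geometrically. So $x_3(z^j)\to0$.

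The sheets of $z^j$ also converge to a plane in the closed upper half-space. After a horizontal translation, $(*)$ therefore holds.

Follow the chain down until $t_N\ge1$, and let $a=5e_1$. By (III.1.1) and (III.1.2),
$$0<u_N(a)=u_0(a)-\sum_{k<N}W_k(a),\qquad u_0(a)=o(1).$$
So $\max_{k<N} W_k(a)\to0$, and (III.1.2) gives $\max_{k\le N} s_k\to0$. Proposition III.1.3 yields $x_3(z_N)<0$ for large $j$. This contradiction proves (III.2.1).

Now let $\Sigma$ be as in the theorem, with $r_0=1$. By (III.2.1), $\varrho\ge c$ at all sufficiently low points of $\Sigma$ over $D_{3/2}$. Near each such point, $\Sigma$ is the graph of a positive solution. Apply the Harnack inequality and interior estimates along chains of disks. The sheet through any point of $B_\epsilon$ then extends to a graph over $D_{5/4}$ with $C^2$ norm at most $C\epsilon$. ∎

As in Corollary I.2.2, we can apply (III.2.1) on each side of a nearly flat sheet. Thus there is $c_2>0$ such that, for every barrier $\Gamma$ of a disk system $\Sigma$,
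$$x\in\Gamma,\ \ \varrho_\Gamma(x)\ge r\quad\Longrightarrow\quad\varrho\ge c_2r\ \text{ on }\Sigma\cap B_{c_2r}(x). \tag{III.2.2}$$

*Proof of Corollary 0.3.* If $\Sigma_1$ meets $B_\epsilon$, then Lemma A.2 gives a barrier for $\Sigma_1$ that meets $B_\epsilon$ at a point where $\varrho_\Gamma\ge c$. Apply (III.2.2). ∎

# Part IV. The proof of Theorem 0.1

## IV.1. Cores near points of large curvature

The next proof follows the doubling argument of [CM2].

**Lemma IV.1.1.** *Let $\Sigma_j$ be disk systems in $B_{R_j}$, with $R_j\to\infty$, whose curvature blows up at a point $y$. Then there are cores $z^j\to y$ whose scales tend to $0$.*

*Proof.* We first show that there is $R_0$ with the following property. If a disk system in $B_{R_0}$ contains $0$ and has $|A|\le2$ and $|A|(0)=1$, then it contains a tight point.

Suppose that it does not. If two points have $\varrho\ge r$ and disjoint intrinsic balls of radius $r$, then they are at least $c\delta r$ apart in $\mathbf R^3$. Otherwise the normal line at one would meet the sheet of the other within distance $\delta r$. Taking $r=1/2$, we see that the area in each unit ball is bounded. So $V(t)=\operatorname{Area}\mathcal B_t(0)\le Ct^3$ for $1\le t\le R_0/2$.

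By Lemma B.1, $V(t)/t^2$ is large when $t$ is large. So, for $R_0$ large, we can choose $t$ such that $V(3t)\le100V(t)$ and $n=V(t)/t^2$ is as large as we wish.

Take a maximal intrinsically $t$-separated set on $\partial\mathcal B_{2t}(0)$. If two points of this circle are at distance at most $t$, then the geodesic triangle that they span with $0$ contains the corresponding sector of $\mathcal B_t(0)$. By Gauss–Bonnet, the angle of the sector plus its total absolute curvature is at most $\pi$. So the sector has area at most $\pi t^2/2$. Each point of the separated set accounts for two such sectors, so the set has at least $n/\pi$ points.

The intrinsic balls of radius $t/2$ about these points are disjoint and lie in $\mathcal B_{3t}(0)$. Half of them therefore have area at most $Ct^2$, and Lemma B.1 gives $\varrho\ge ct$ at their centers. Two of these centers are within $Cn^{-1/3}t$ of each other in $\mathbf R^3$. For large $n$ this is a contradiction.

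The usual point selection argument now gives tight points $x_j\to y$ in $\Sigma_j$. By (III.2.2), $\varrho(x_j)\to0$. Apply Lemma II.3.1. ∎

## IV.2. A spiral does not fit in a half-space

For the area functional, the analogue of the next proposition is the properness result of [CM6].

**Proposition IV.2.1.** *Assume $(*)$. Then no bounded sequence of cores has scales converging to a positive number.*

*Proof.* Suppose that one does. Follow its chain in both directions. Pass to a subsequence so that $z_k$, $s_k$ and the sheet of $z_k$ converge for each $k\in\mathbf Z$. The limit sheets extend to $\rho=\infty$. In Step 1 the notation refers to these limits.

*Step 1: the scales vary polynomially.* Fix $k$. In polar coordinates about $p_k$, the limit sheets fit together to form one multi-valued graph over the wedge
$$\log(\rho/s_k)\ge2+|\theta|/50.$$
On it, $|W|$ is a positive solution of a divergence form equation that is uniformly elliptic in the coordinates $(\log\rho,\theta)$.

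Let $n=|l-k|\ge2$. A Harnack chain of $O(\log n)$ balls leads from the core $z_k$ out to radius $s_ke^{4n}$ and around to the $l$-th turn. Another such chain, in the wedge for $l$, leads from there in to $z_l$. At a core, $|W|$ is comparable to the scale. Hence
$$s_l\ge c\,n^{-C}s_k. \tag{IV.2.2}$$

Given $N$, call $k$ *regular* if $s_l\ge s_k/2$ whenever $|l-k|\le N$. From an irregular index we can move by at most $N$ and halve the scale. By (IV.2.2), this can be repeated only boundedly often. So every index is within some $M=M(N)$ of a regular one.

*Step 2: short connections.* We claim that there are $N$ and $C$ such that, for each regular $k$ and all large $j$, the points $z_k$ and $z_k^+$ are joined in $\Sigma_j$ by a curve of $\hat g$-length at most $C$.

Scale so that $s_k=1$ and $z_k=0$. By Lemma II.1.1(2), it suffices to bound $\varrho$ from below, and the area from above, in $B_{3C_1}$. By (III.2.2), $\varrho$ is bounded above there.

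If either bound fails along a diagonal sequence, then Lemma IV.1.1 or Lemma II.3.1 gives cores with scales tending to $0$ in a ball $B_{C'}$. Here $C'$ does not depend on $N$. Their sheets converge to a plane that meets $\overline{B_{C'}}$. Our spiral is connected and cannot cross this plane. So the plane is horizontal and the spiral lies on one side of it.

On the other hand, follow the chain from $k$ in either direction until the sum $r$ of the scales first exceeds $N/4$. By regularity this takes at most $N$ steps. Evaluate (III.1.1) and (III.1.2) at $p_k+3re_1$. The spiral reaches heights above $cr^{9/10}-Cr^{1/2}$ and below $-(cr^{9/10}-Cr^{1/2})$. For large $N$ this is a contradiction.

*Step 3: parabolicity.* For each large multiple $n$ of $10M$, choose regular indices $k$ and $k'$ within $M$ of $n$ and $-n$. Form a closed curve $c_n\subset\Sigma_j$ from four pieces:

- the path on the spiral that runs from $z_k$ in the direction $e_1$ out to the circle $|x-p_0|=e^n$, around that circle to the turn $k'$, and back in to $z_{k'}$;
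- the image of this path under $x\mapsto x^+$;
- the two connections from Step 2.

Its $\hat g$-length is at most $Cn$. For different $n$, the first pieces have disjoint $\hat g$-neighborhoods of a fixed size. So do the second pieces. Every point of $c_n$ is within bounded $\hat g$-distance of one of these two pieces. Since $\hat g$-balls have bounded area, the unit $\hat g$-neighborhoods of the $c_n$ have bounded overlap.

Let $E$ be a fixed compact part of the sheet of $z_0$ that makes one full turn. The ray from $E$ to infinity on that sheet crosses the first piece of $c_n$ exactly once. It misses the second piece, which has the opposite orientation in $\Sigma_j$. Far out on the ray, $w/\varrho\to0$, so those points are far in $\hat g$ from every core. By this and the bounded overlap, only finitely many of the connections meet $E$ or the ray. Thus, for all large $n$, the winding number $m_n$ of $c_n$ is nonzero on $E$.

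Put
$$\phi_n=\max\{0,\,1-10\operatorname{dist}_{\hat g}(\cdot,\operatorname{supp}m_n)\}.$$
Then $\phi_n=1$ on $E$, and $\int|\nabla\phi_n|^2\le Cn$ by conformal invariance. Let $\phi$ be a convex combination of finitely many $\phi_n$, with weights proportional to $1/n$. Then $\phi=1$ on $E$, and
$$\int|\nabla\phi|^2\le C\Big/\sum\frac1n .$$
This can be made arbitrarily small.

The $\hat g$-balls about $z_0$ converge to a connected $F$-minimal surface. By $(*)$ it does not cross $\{x_3=0\}$, and it is not contained in that plane because $W\ne0$. So it lies strictly on one side. By the convex hull property, $h=|x_3|$ is positive on the support of $\phi$ for large $j$.

Now use (0.4) with $X=(\phi^2/h)\,DF(e_3)$. The vector
$$Y=F(\nu)DF(e_3)-\langle\nu,DF(e_3)\rangle DF(\nu)$$
is tangent to $\Sigma_j$, and (0.4) says that $\int\langle Y,\nabla(\phi^2/h)\rangle=0$. Ellipticity gives $\langle Y,e_3\rangle\ge c|\nabla x_3|^2$ and $|Y|\le C|\nabla x_3|$. Therefore
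$$\int_E|\nabla\log h|^2\le C\int|\nabla\phi|^2 .$$
Let $j\to\infty$, and then use more and more loops. We find that $x_3$ is constant on the limit of $E$. This contradicts $W\ne0$. ∎

## IV.3. The singular curve

*Proof of Theorem 0.1.* Pass to a subsequence so that, at each point, the curvature either blows up or is bounded in a neighborhood. This is the elementary Lemma I.1.4 of [CM4]. Let $\mathcal S$ be the set of points of the first kind. It is closed and nonempty.

For $y\in\mathcal S$, Lemma IV.1.1 gives cores converging to $y$ with scales tending to $0$. Along subsequences, their sheets converge to planes through $y$. Two such planes cannot cross, so we may assume that all of them are horizontal.

Apply (III.2.2) at the points of these sheets. This gives
$$|x_3-y_3|\ge c\,|\pi(x)-\pi(y)|\qquad\text{for all }x,y\in\mathcal S. \tag{IV.3.1}$$
In particular, $x_3(\mathcal S)$ is closed.

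Fix $y\in\mathcal S$ and $\ell_0\in(0,1]$, and follow the chain down from a core near $y$ as in Proposition III.1.3. Its positions and scales are bounded. By Proposition IV.2.1, its scales tend to $0$ uniformly. So its last core subconverges to a point of $\mathcal S$ that is lower than $y$ by an amount between $\sigma\ell_0$ and $\ell_0$. The same argument applies going up.

Since $\ell_0$ is arbitrary, the closed set $x_3(\mathcal S)$ has no gaps and no endpoints. So it is all of $\mathbf R$. By (IV.3.1), $\mathcal S$ is a Lipschitz graph over the $x_3$-axis. This proves (2) and (3).

Away from $\mathcal S$ the curvature is locally bounded. Every horizontal plane is a limit of sheets, and no other limit of pieces of $\Sigma_j$ can cross these planes. This proves (1). ∎

# Appendix A. Stable surfaces

We use the following theorem of Castillon [Ca]. *Let $\hat g$ be a complete metric on a noncompact connected orientable surface. Suppose that, for some $a>1/4$,*
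$$\int|\nabla\phi|^2+a\hat K\phi^2\ge0$$
*for all compactly supported $\phi$. Then the surface is conformal to $\mathbf C$ or to $\mathbf C\setminus\{0\}$.*

The conformal change in the next proof is the one used for minimal surfaces in [MPR].

**Lemma A.1.** *Let $G$ be a connected two-sided stable $F$-minimal immersed surface. Suppose that all its divergent paths of finite length converge in $\mathbf R^3$ to one point. Then $G$ lies in a plane.*

*Proof.* The statement is invariant under linear maps, so we may assume (P) in the given coordinates. Take the point to be $0$, and remove its preimage from $G$. The metric $\hat g=|x|^{-2}g$ is then complete.

By the Cayley–Hamilton theorem, $\operatorname{tr}(\Psi A^2)=-K\operatorname{tr}\Psi$. So the stability inequality $\int\langle\Psi\nabla\phi,\nabla\phi\rangle\ge\int\operatorname{tr}(\Psi A^2)\phi^2$ gives
$$\int|\nabla\phi|^2\ge\tfrac25\int|K|\phi^2 .$$

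The principal curvatures have opposite signs, and their absolute values differ by a factor of at most $5$. So the mean curvature vector satisfies $|H|^2\le\frac{16}5|K|$. Hence
$$\Delta\log|x|=\frac{2|x^\perp|^2}{|x|^4}+\frac{\langle H,x\rangle}{|x|^2}\ge-\frac{|H|^2}8\ge-\frac25|K|.$$
Thus $\hat K\,d\hat A\ge-\frac75|K|\,dA$, and Castillon's hypothesis holds with $a=2/7$. So $G$ is parabolic. Cutoff functions with energy tending to zero now give $K\equiv0$, and hence $A\equiv0$. ∎

By the usual blow-up argument, a two-sided stable $F$-minimal surface therefore satisfies $|A|\le C/\operatorname{dist}(\cdot,\partial)$. The next lemma is the barrier construction of [MY].

**Lemma A.2.** *Let $\Sigma',\Sigma''$ be disjoint properly embedded $F$-minimal surfaces in $B_1$. In $B_{1/2}$ there is a barrier $\Gamma$ for $\Sigma'\cup\Sigma''$ that meets every path from $\Sigma'$ to $\Sigma''$. It satisfies $\varrho_\Gamma\ge c$ on $B_{1/4}$.*

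*Proof.* Cut a ball of radius between $1/2$ and $1$ open along $\Sigma'\cup\Sigma''$. Minimize $\int F(\nu)$ among the relative boundaries that separate the copies of $\Sigma'$ from those of $\Sigma''$, with no condition on the sphere.

Near each point of these copies, their translates form an $F$-minimal foliation, which gives a calibration. So the minimizer is locally minimizing without the constraint. Such minimizers are smooth in dimension three [ASS]. By the strong maximum principle, each component either misses the copies or is one of them.

Every component is stable, since minimality on one side suffices for stability. The curvature estimate above gives the bound on $\varrho_\Gamma$. ∎

# Appendix B. Area bounds

The first lemma is of the type proved in [SS] and [W1].

**Lemma B.1.** *Let $\mathcal B_r(x)$ be a relatively compact intrinsic ball in a disk system, with area at most $ar^2$. Then $|A|\le C(a)/r$ on $\mathcal B_{r/4}(x)$.*

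*Proof.* Since $K\le0$, Gauss–Bonnet gives $\int_{\mathcal B_{r/2}(x)}|K|\le Ca$. If the lemma failed, a blow-up would give a complete, simply connected, nonflat $F$-minimal surface with finite total curvature.

On this surface, $|A|$ times the distance to a base point tends to zero at infinity. Otherwise a second point selection would give a nonflat piece with zero total curvature. So large intrinsic circles, rescaled, converge to a covering of a planar circle of degree $1+\frac1{2\pi}\int|K|>1$.

The original embedded surfaces would then contain a connected compact graph over an annulus with more than one sheet. This is impossible, since the sheets of an embedded graph are ordered by height. ∎

The last lemma is a case of White's area blow-up principle [W2]. See [DDH] for the anisotropic version.

**Lemma B.2.** *Let $c_j$ be closed curves in disk systems $\Sigma_j$, all contained in a fixed ball, with winding numbers $m_j$. Suppose that their lengths are bounded on compact subsets of $\mathbf R^3\setminus\{p,q\}$. Then so are the integrals $\int|m_j|$.*

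*Proof.* Let $Z$ be the compact set of points near which $\int|m_j|$ is unbounded. Suppose that $Z\not\subset\{p,q\}$. We first find a point $z\in Z\setminus\{p,q\}$ and a function $\varphi$ such that $\varphi|_Z$ has a local maximum at $z$, and
$$\nabla\varphi(z)\ne0,\qquad \operatorname{div}DF(\nabla\varphi)(z)>0 .$$

If $Z$ is not contained in the segment $[p,q]$, take $\varphi=|x-o|^2$. Here $o$ is the center of a ball that contains the segment but not all of $Z$. Otherwise, choose coordinates with $z=0$ and the segment on the $x_3$-axis, and take $\varphi=x_1-x_3^2+Mx_2^2$ with $M$ large. Subtracting $|x-z|^4$ makes the maximum strict.

Put $Y=DF(\nabla\varphi)$ and $n=\nabla\varphi/|\nabla\varphi|$. Let $\tau$ be the distance from $\nu$ to $\{\pm n\}$. Near $z$, ellipticity and the identity $\langle n,D_vY\rangle=0$ show that the integrand of (0.4) for $X=\psi(\varphi)Y$ is at least
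$$c\,\psi'\tau^2+\psi\,(c-C\tau).$$
Take $\psi(t)=(e^{\kappa(t-\varphi(z)+\eta)}-1)_+$ with $\kappa$ large. Then the integrand is at least $c\psi/2$.

Multiply $X$ by a cutoff function that equals one near $z$ and is supported away from $p$ and $q$. For small $\eta$, the terms involving the gradient of the cutoff are supported in a compact set that misses $Z$, so they have bounded integrals. The first variation, weighted by $|m_j|$, is bounded by a multiple of the length of $c_j$ in the support. So $\int|m_j|$ is bounded near $z$, a contradiction. ∎
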